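\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Nm}{\mathrm{N}}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{subsection}

\begin{document}

\title{On Brauer groups of fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjecture of Brumer and Rosen for all fields of positive characteristic: each primary component of the Brauer group is zero or contains a non-zero divisible subgroup. The main step is to show that for such a field $F$ and a root of unity $\zeta$, the group $K_2(F(\zeta))$ is generated up to torsion by symbols having one entry in $F$. As a corollary, a field whose multiplicative group is divisible has trivial Brauer group. This answers a question of Mahdavi-Hezavehi.
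\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a field and $p$ a prime number, and denote by $\Br(F)\{p\}$ the $p$-primary component of the Brauer group of $F$. Every divisible torsion abelian group is the Brauer group of some field \cite{Mer85}. In 1968 Brumer and Rosen \cite{BR} proposed the following constraint in the other direction.

\begin{conj}
The group $\Br(F)\{p\}$ is zero, or is an elementary abelian $2$-group, or contains a non-zero divisible subgroup.
\end{conj}

If $p$ is the characteristic of $F$, it is classical that $\Br(F)\{p\}$ is divisible. Using the theorem of Merkurjev and Suslin \cite{MS}, Merkurjev \cite{Mer83} proved the conjecture when $[F(\mu_p):F] \leq 3$, and so for $p=2,3$. The case $p=5$ follows from work of Matzri \cite{Mat}. For odd $p$ these results rest on the generation of the $p$-torsion of $\Br(F)$ by cyclic algebras of degree $p$. Whether this holds for all $F$ and $p$ is an open question going back to Albert. Belmans and Van den Bergh \cite{BV} recently showed that division algebras of degree $5$ are even cyclic. We refer to the survey \cite{ABGV} for the history of these problems. It asks in particular whether $\Z/7\Z$ is the Brauer group of a field.

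In this paper we prove the conjecture for every field of positive characteristic and every $p$. In this case the second alternative is not needed: $\Br(F)\{p\}$ is zero or contains $\Q_p/\Z_p$ (Theorem \ref{t:BR}). In particular, in positive characteristic a finite Brauer group is trivial. Our method does not apply in characteristic zero, where the conjecture remains open.

The substitute for Albert's question is a statement in Milnor $K$-theory. For a finite extension $E/F$, let $\{F^\times,E^\times\}$ be the subgroup of $K_2(E)$ generated by the symbols $\{a,u\}$ with $a \in F^\times$. It is the whole group if $[E:F] \leq 3$ (\cite{BT}, \cite{Mer83}), but not always if $[E:F]=4$ (see \cite{Bec}). We show that if $F$ has positive characteristic and $E$ is generated over $F$ by a root of unity, then $K_2(E)/\{F^\times,E^\times\}$ is a torsion group, whatever the degree (Theorem \ref{t:K2}). It follows that cyclic algebras generate the $p$-primary Brauer group at the top of the cyclotomic $\Z_p$-tower. We descend to $F$ using a norm-compatible family in this tower.

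There are two further applications, both in section \ref{s:cyclic}. Mahdavi-Hezavehi asked whether $\Br(F)=0$ as soon as $F^\times$ is divisible. This was known in characteristic zero (see \cite[\S 3]{ABGV} and \cite{HW}), and Corollary \ref{c:MH} settles the remaining case. Min\'a\v{c} and Wadsworth \cite{MW} studied whether the Brauer group of the maximal Galois $p$-extension of $F$ can have $p$-torsion, since this would produce non-cyclic division algebras of degree $p$. Corollary \ref{c:MW} rules this out in positive characteristic.

Let us explain the proof of Theorem \ref{t:K2}. As in \cite{Mil} and \cite{BT}, we write elements of $E=F(\zeta)$ as polynomials in $\zeta$ and argue by induction on the degree. A linear form on $K_2(E)$ which vanishes in degrees $<n$ gives a character of $(F[t]/f)^\times$ for each irreducible $f$ of degree $n$. The classical argument kills these characters only when $n$ is large compared with $[E:F]$. In positive characteristic we have an additional relation. If $\zeta^q=\zeta$, then $f(\zeta)^q$ is the value at $\zeta$ of a second polynomial of the \emph{same} degree. This forces the character to be invariant under a large group of linear transformations. In section \ref{s:frob} we deduce that it only depends on reductions at the valuations where the coefficients of $f$ reduce into $\F_q$ (Proposition \ref{p:cong}). The main difficulty is to remove these valuations. In section \ref{s:lower} we let $f$ vary near them, and show that the resulting characters fit together into a new Steinberg symbol, to which the induction hypothesis applies.

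\section{Notation}

Let $\ell$ be a prime number. In sections \ref{s:prelim} to \ref{s:lower}, $F$ is a perfect field of characteristic $\ell$.

Valuations of $F$ have arbitrary rank, and the trivial one is allowed. For a valuation $w$ we denote by $\OO_w$, $\mm_w$ and $k_w$ its ring, maximal ideal and residue field. We write it multiplicatively as $|\cdot|_w$, and a bar denotes reduction modulo $\mm_w$. The field $k_w$ is perfect and the value group is $\ell$-divisible. For $g \in F[t]$, $|g|_w$ is the maximum of the values of the coefficients of $g$. We usually omit the index $w$. A relation holds ``on $X$'' if it holds for every $w$ in the set $X$ of valuations.

Given a power $q>1$ of $\ell$, let $\varphi$ be the automorphism of $F(t)$ which fixes $t$ and is the $q$-th power map on $F$. For $h \in F[t]$ we let $\Delta_h = h-\varphi h$.

\section{Preliminaries}
\label{s:prelim}

\subsection{Holomorphy rings}

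The following construction of Pr\"ufer domains is well known (\cite{Gil}, \cite{Roq}).

\begin{lemm} \label{l:prufer}
Let $f \in F[t]$ be monic of degree $n \geq 1$, with no root in $F$. Let $Z_1$ be the set of valuations $w$ such that $f \in \OO_w[t]$ and $\bar f$ has no root in $k_w$, and let $R_1 = \bigcap_{w \in Z_1} \OO_w$.
\begin{enumerate}
\item Every valuation whose ring contains $R_1$ belongs to $Z_1$.
\item If $R_1 \subset R' \subset F$ is a ring, all its localizations at primes are valuation rings of $F$. In particular $R'$ is an intersection of valuation rings, and its non-zero finitely generated fractional ideals are invertible.
\end{enumerate}
\end{lemm}
\begin{proof}
For $a \in F$ we have $|f(a)| = \max(1,|a|)^n$ on $Z_1$. So $R_1$ contains the coefficients $f_i$ of $f$ and the elements $a^i/f(a)$ for $0 \leq i \leq n$. This gives the first point. Since $\sum_i f_i a^i/f(a)=1$, one of the $a^i/f(a)$ is a unit in any given localization of $R'$ at a prime. This localization therefore contains $a$ or $a^{-1}$.
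\end{proof}

\subsection{Perfect subrings}

We will need a form of the fact that a universal homeomorphism of perfect schemes is an isomorphism (see \cite[\S 3]{BS}).

\begin{lemm} \label{l:perfect}
Let $A$ be a perfect subring of $F$ and $x \in F$. Assume that for every algebraically closed field $\Omega$, any two places $F \to \Omega \cup \{\infty\}$ which are finite and equal on $A$ are finite and equal at $x$. Then $x \in A$.
\end{lemm}
\begin{proof}
The element $x$ lies in every valuation ring containing $A$, so $A'=A[x]$ is finite over $A$. Any homomorphism $A' \to \Omega$ extends to a place, and so it is determined by its restriction to $A$. Thus above each prime of $A$ there is a single prime of $A'$. The residue extension is purely inseparable, hence trivial.

Suppose that $A' \neq A$, and localize at a minimal prime $\mathfrak{p}$ of the support of $A'/A$. Now every element of $\mathfrak{p}$ has a power which kills $A'/A$. Every element of $A'$ has the form $a+y$ with $a \in A$ and $y$ in the radical of $\mathfrak{p}A'$. For $s$ large $y^{\ell^s} \in A$, so $y \in A$. This is a contradiction.
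\end{proof}

\section{Frobenius symbols}
\label{s:frob}

\subsection{Filtration by the degree}
\label{s:setup}

For $n \geq 0$ let $U_n$ be the subgroup of $F(t)^\times$ generated by the non-zero polynomials of degree at most $n$.

\begin{defi}
A \emph{Frobenius symbol} of degree $n$ (relative to $q$) is an antisymmetric bimultiplicative map $S : U_n \times U_n \to \Q$ such that
\begin{enumerate}
\item $S(x,1-x)=0$ whenever $x$ and $1-x$ belong to $U_n$,
\item $S(x,c)=0$ for $x \in U_n$ and $c \in F^\times$,
\item $S(x,\varphi y)=qS(x,y)$ for $x,y \in U_n$.
\end{enumerate}
\end{defi}

\begin{theo} \label{t:symbols}
Every Frobenius symbol is zero.
\end{theo}

The proof is by induction on $n$, for all $q$ at once, and ends in section \ref{s:end}. If $h \neq h'$ are monic of degree $n$, the first condition for $x=h/(h-h')$ gives
\begin{equation} \label{e:line}
S(h,h') = S(h,h-h') - S(h',h-h').
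\end{equation}
This proves the theorem for $n \leq 1$. From now on $n \geq 2$, and we assume the theorem in degree $n-1$. So $S$ vanishes on $U_{n-1} \times U_{n-1}$. By \eqref{e:line} it is enough to show that $S(f,U_{n-1})=0$ for every monic irreducible $f$ of degree $n$. Replacing $q$ by a power, we can assume that
\begin{equation} \label{e:bigq}
\text{every field of characteristic $\ell$ with at most $n^2$ elements embeds in $\F_q$.}
\end{equation}
Let $P$ be the set of non-zero polynomials in $F[t]$ of degree $<n$.

\begin{lemm} \label{l:char}
Let $f$ be monic irreducible of degree $n$. The homomorphism $S(f,\cdot)$ on $U_{n-1}$ factors through a homomorphism $\chi_f : (F[t]/f)^\times \to \Q$, which is trivial on $F^\times$.
\end{lemm}
\begin{proof}
For $g_1,g_2 \in P$ write $g_1g_2 = g_3+fg_4$ with $g_3 \in P$ and $g_4 \in P \cup \{0\}$. We have to show that $S(f,g_1g_2)=S(f,g_3)$. This is clear if $g_4=0$. Otherwise it is the relation $S(x,1-x)=0$ for $x=fg_4/(g_1g_2)$.
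\end{proof}

If $\varphi f=f$ then $q\chi_f=\chi_f$, and so $\chi_f=0$. In the rest of section \ref{s:frob} we fix a monic irreducible $f$ of degree $n$ with $\varphi f \neq f$. Let $L=F[t]/f$, let $\theta \in L$ be the image of $t$, and let $\Nm$ be the norm from $L$ to $F$. We write
\[ \chi=\chi_f, \qquad \Delta=\Delta_f, \qquad \kappa = \varphi f/f \in F(t), \qquad \pi = \mathrm{Res}(f,\varphi f) = \pm \Nm(\Delta(\theta)) \in F^\times. \]
Let $e_0,\dots,e_{n-1} : L \to F$ be the coordinates in the basis $1,\theta,\dots,\theta^{n-1}$. We keep the notation $Z_1$, $R_1$ of Lemma \ref{l:prufer}.

\subsection{Reflections and transvections}

Let $\mathcal{G}$ be the group of $F$-linear automorphisms $\gamma$ of $L$ such that $\chi \circ \gamma = \chi$ on $L^\times$. It is normalized by the multiplications by elements of $L^\times$. For a linear form $\lambda$ on $L$ with $\lambda(1)=0$, let $\tau_\lambda(x)=x+\lambda(x)$. Define an additive group $M$ and a ring $A$ by
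\[ M = \{\lambda \mid \lambda(1)=0,\ \tau_\lambda \in \mathcal{G}\}, \qquad A = \{c \in F \mid cM \subset M\}. \]
For $a \in F$ define a linear form $\mu_a$ on $L$ by
\[ \mu_a\bigl(g(\theta)/\Delta(\theta)\bigr) = g(a)/f(a) \quad \text{for } \deg g<n. \]
We have $\mu_a(1)=1-\kappa(a)$. Let $\lambda_{a,b} = \mu_a(1)\mu_b-\mu_b(1)\mu_a$.

The pseudo-reflections in the next proof appear because two companion matrices differ in rank one, as in Levelt's description of hypergeometric groups (see \cite{BH}).

\begin{lemm} \label{l:M}
\begin{enumerate}
\item For $a,b \in F$ we have $\kappa(a)^{\pm 1} \in A$ and $\lambda_{a,b} \in M$.
\item The form $\sum_{i \geq 1} c_ie_i$ belongs to $M$ if and only if $\sum_{i \geq 1} c_i^qe_i$ does. The ring $A$ is perfect.
\item If $\lambda,\mu,\nu \in M$, $z \in L^\times$ and $\mu(z)=0$, then $\nu(z)\lambda(z^{-1})\mu \in M$.
\end{enumerate}
\end{lemm}
\begin{proof}
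1. Let $g \in P$ and $c=g(a)/f(a)$. The polynomial $h=g-cf$ is non-zero, has degree at most $n$ and is divisible by $t-a$, so $h \in U_{n-1}$. It is congruent to $g$ modulo $f$, and to $g-c\Delta$ modulo $\varphi f$. Since $S(\varphi f,\cdot)=qS(f,\cdot)$, Lemma \ref{l:char} for $f$ and for $\varphi f$ gives
\[ S(f,g)=S(f,h)=S(f,g-c\Delta). \]
Thus $\rho_a : x \mapsto x-\mu_a(x)$ belongs to $\mathcal{G}$. We conclude using
\[ \rho_a\tau_\lambda\rho_a^{-1} = \tau_{\kappa(a)\lambda}, \qquad \rho_a\rho_b = \tau_{\lambda_{a,b}}\rho_b\rho_a. \]

2. The semilinear bijection $g(\theta) \mapsto (\varphi g)(\theta)$ of $L$, where $\deg g<n$, multiplies $\chi$ by $q$. So it normalizes $\mathcal{G}$. It conjugates the transvection attached to $\sum c_ie_i$ into the one attached to $\sum c_i^qe_i$. It follows that $A$ is stable under $q$-th roots, and hence under $\ell$-th roots.

3. The map $\gamma : x \mapsto x+\mu(zx)z^{-1}$ is conjugate to $\tau_\mu$ by $z$, so $\gamma \in \mathcal{G}$. It fixes $1$, so $\gamma^{-1}\tau_\lambda\gamma = \tau_{\lambda \circ \gamma}$. Therefore $M$ contains
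\[ \mu' = \lambda \circ \gamma-\lambda : x \mapsto \lambda(z^{-1})\mu(zx). \]
We have $\mu'(z^{-1})=0$, and we apply the same argument to $(\nu,\mu',z^{-1})$ instead of $(\lambda,\mu,z)$.
\end{proof}

\subsection{The ring of multipliers}

\begin{prop} \label{p:A}
We have $\pi R_1 \subset A$.
\end{prop}
\begin{proof}
We check the hypothesis of Lemma \ref{l:perfect} for $x \in \pi R_1$.

Let $w$ be a valuation with $A \subset \OO_w$. By Lemma \ref{l:M}, $|f(a)|=|(\varphi f)(a)|$ for all $a \in F$. We first show that $f \in \OO_w[t]$. Extend $w$ to an algebraic closure, and let $\theta_i$ be the roots of $f$, so that the $\theta_i^q$ are the roots of $\varphi f$. Suppose that $\rho=\max_i|\theta_i|>1$. The group $|F^\times|$ is $\ell$-divisible and contains a positive power of $\rho$. So there is $a \in F$ with $\rho<|a|<\rho^q$ and $|a| \neq |\theta_i|^q$ for all $i$. Then $|f(a)|=|a|^n<|(\varphi f)(a)|$, a contradiction.

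Suppose that $w \notin Z_1$. For $a \in \OO_w$ we have $|f(a^q)|=|(\varphi f)(a^q)|=|f(a)|^q$. The resultant $\pi$ lies in the ideal $(f,\varphi f)$ of $\OO_w[t]$, so evaluating at $a^{q^j}$ gives $|\pi| \leq |f(a)|^{q^j}$ for all $j$. Since $|f(a)|<1$ for some $a \in \OO_w$, it follows that $\pi$ is not a unit in the valuation ring
\[ \OO' = \OO_w[1/f(a) \mid a \in \OO_w]. \]
Moreover $f(a)$ is a unit in $\OO'$ for every $a \in \OO'$. Indeed if $a \notin \OO_w$, then $a$ is a unit in $\OO'$ and $|f(a)|=|a|^n$. So $R_1 \subset \OO'$, and $x$ lies in the maximal ideal of $\OO'$, which is contained in $\mm_w$.

We have shown that $x \in \OO_w$ in all cases, and that $x \in \mm_w$ if $|\pi|<1$. If $|\pi|=1$ then $w \in Z_1$, the function $\bar\kappa \in k_w(t)$ has degree $n$, and $k_w$ has more than $n^2$ elements by \eqref{e:bigq}.

Now let $\omega_1,\omega_2$ be places which are finite and equal on $A$, with valuation rings $\OO_1,\OO_2$. We can assume that $\omega_1(\pi) \neq 0$, and we will show that $\omega_1=\omega_2$. Let $k$ be the residue field of $\OO_1$. If $a \in \OO_1 \smallsetminus \OO_2$ then $\omega_2(\kappa(a))=1$, so $\bar\kappa(\bar a)=1$ in $k$. Thus the image of $\OO_1 \smallsetminus \OO_2$ in $k$ has at most $n$ elements. If $\OO_1 \cap \OO_2$ were a proper subgroup of $\OO_1$, then $k$ would be the union of this image and one of its translates. This is impossible because $2n \leq n^2$. So $\OO_1 \subset \OO_2$. Then $\omega_2(\pi) \neq 0$, and $\OO_1=\OO_2$ by symmetry.

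So $\omega_1,\omega_2$ are two embeddings $k \to \Omega$ which agree on $\bar\kappa(k)$. If $k$ is finite, $\bar\kappa(k)$ has at least $\mathrm{card}(k)/n > \mathrm{card}(k)^{1/2}$ elements. It generates $k$, and we are done.

Suppose that $k$ is infinite, and let $G$ be the Zariski closure of $(\omega_1,\omega_2)(k)$ in $\Omega^2$. It is a subring, contained in the curve $(\omega_1\bar\kappa)(X)=(\omega_2\bar\kappa)(Y)$, so it has dimension one. Its component group and the kernels of its two projections are finite $k$-vector spaces, hence trivial. Thus $G \simeq \mathbb{G}_a$, and both projections have the form $X \mapsto cX^{\ell^i}$. Since $(1,1) \in G$, we get $\omega_2=\omega_1^{\ell^j}$ for some $j \in \Z$. The set $\bar\kappa(k)$ is infinite, so $j=0$.
\end{proof}

Let $Z \subset Z_1$ be the set of $w$ for which $\bar f$ is irreducible, and let
\[ R=\bigcap_{w \in Z}\OO_w, \qquad B=\{w \in Z \mid |\pi|<1\} = \{w \in Z \mid |\Delta|<1\}. \]
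Any $w \in Z$ extends uniquely to $L$, with residue field $k_w[t]/\bar f$. We have $|x|=\max_i|e_i(x)|$ and $|\Nm(x)|=|x|^n$ for $x \in L$.

\begin{prop} \label{p:M}
Let $c \in F$ be such that $|c|<1$ on $B$.
\begin{enumerate}
\item There is $s \geq 0$ such that $|c|<|\pi|^{1/\ell^s}$ on $B$.
\item If $c \in R$, then $ce_i \in M$ for $1 \leq i \leq n-1$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $e$ be one of $e_1,\dots,e_{n-1}$, and let $W$ be the $R_1$-module spanned by the $\lambda_{a,b}$. Consider $w \in Z_1$ with $|\pi|=1$. By \eqref{e:bigq} there are $a_1,\dots,a_n \in \OO_w$ with distinct reductions. Since $\Delta(\theta)$ is a unit in $\OO_w[\theta]$, the $\mu_{a_i}$ form a basis of the dual of $\OO_w[\theta]$. Write $e=\sum_i c_i\mu_{a_i}$ with $c_i \in \OO_w$, and choose $j$ such that $\mu_{a_j}(1)$ is a unit. As $e(1)=0$, we have
\[ \mu_{a_j}(1)\,e = \sum_i c_i\lambda_{a_j,a_i}, \]
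so $e \in \OO_wW$. By Lemma \ref{l:prufer} all localizations of $R_1[1/\pi]$ at primes are among these rings $\OO_w$. Therefore $\pi^Ne \in W$ for some $N$, and $\pi^{N+1}R_1e \subset M$ by Proposition \ref{p:A}. The ring $R_1$ is perfect, so the second point of Lemma \ref{l:M} gives
\[ \pi^{1/\ell^s}R_1e \subset M \quad \text{for all } s \geq 0. \]

Let $R'$ be the $R_1$-algebra generated by the products $e_i(z)e_j(z^{-1})$, for $i,j \geq 1$ and $z \in L^\times$ with $e(z)=0$. We apply the third point of Lemma \ref{l:M} repeatedly, taking for $\nu$ and $\lambda$ the forms $e_i$ and $e_j$ multiplied by small positive powers of $\pi$. This gives $\pi^{1/\ell^s}R'e \subset M$ for all $s$.

We claim that every $w$ with $R' \subset \OO_w$ belongs to $Z$. We know that $w \in Z_1$. If $w \notin Z$, then $\bar f=f_1f_2$ with both factors of degree at least $2$. The multiples of $f_1$ of degree $<n$ form a space of dimension at least $2$. So there is $z \in \OO_w[\theta]$ with $e(z)=0$ whose reduction is a non-zero multiple of $f_1$. Some $e_i(z)$ with $i \geq 1$ is a unit, so $e_j(z^{-1}) \in \OO_w$ for all $j \geq 1$. Write $z^{-1}=b+y$ with $b \in F$ and $y \in \OO_w[\theta]$. Applying $e_i$ to $bz=1-yz$ shows that $b \in \OO_w$. So $z$ is a unit in $\OO_w[\theta]$, although its reduction is a zero divisor. This proves the claim.

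Clearly $R' \subset R$, so $R'=R$ by the claim and Lemma \ref{l:prufer}. The claim also shows that every prime of $R$ containing $\pi$ comes from some $w \in B$. If $c \in R$, it thus lies in the radical of $\pi R$. As $R$ is perfect, $c \in \pi^{1/\ell^s}R$ for some $s$. This proves the second point, and the first one for $c \in R$ after increasing $s$. In general $c/\Nm(1+c\theta)$ belongs to $R$ and has the same value as $c$ on $B$.
\end{proof}

\subsection{A congruence property}

For $w \in Z$ and $x,y \in L^\times$ let
\[ |x \wedge y| = \max_{i,j}|e_i(x)e_j(y)-e_j(x)e_i(y)| = |y|\min_{c \in F}|x-cy|. \]
The second expression shows that $|x \wedge y|=|y|^2\,|(x/y) \wedge 1|$.

\begin{lemm} \label{l:move}
Let $x,y \in L^\times$. If $|x-y|^2 \leq |x \wedge y|$ on $Z$, with strict inequality on $B$, then $\chi(x)=\chi(y)$.
\end{lemm}
\begin{proof}
We can assume that $x \neq y$. Let $u=y/(x-y)$. Then
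\[ \max_{i \geq 1}|e_i(u)| = |u \wedge 1| = |x \wedge y|/|x-y|^2 \]
is $\geq 1$ on $Z$ and $>1$ on $B$. The fractional ideal $I$ of $R$ generated by the $e_i(u)$ for $i \geq 1$ is invertible, so $1=\sum_{i \geq 1}c_ie_i(u)$ with $c_i \in I^{-1}$. We have $c_i \in R$ and $|c_i|<1$ on $B$. By Proposition \ref{p:M}, $\sum c_ie_i \in M$. Hence $\chi(u+1)=\chi(u)$, which is the desired equality.
\end{proof}

For $w \in Z$ and $x \in L^\times$, let $[x]_w \in (k_w[t]/\bar f)^\times/k_w^\times$ be the class of the reduction of $x/c$, for any $c \in F^\times$ with $|c|=|x|$. It is multiplicative in $x$.

\begin{prop} \label{p:cong}
If $x \in L^\times$ satisfies $[x]_w=1$ for all $w \in B$, then $\chi(x)=0$.
\end{prop}
\begin{proof}
Let $K$ be the group of these elements $x$.

\emph{Elements of degree at most $n-2$.} Suppose that $x=g(\theta) \in K$ with $\deg g \leq n-2$. If $B \neq \emptyset$ we scale $g$ so that $g(0)=1$. Choose $j \geq 1$ such that $(q^j-1)/n \in \Z[1/\ell]$, and let
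\[ g_1=\Nm(x)^{(1-q^j)/n}\,\varphi^jg. \]
Then $|g_1|=|g|$ on $Z$, and $|g-1|,|g_1-1|<1$ on $B$. By Proposition \ref{p:M} we can choose $\delta=\pi^{1/\ell^s}$ with $|g-1|,|g_1-1|<|\delta|$ on $B$. Let $y=(1+\delta\theta)g_1(\theta)$. On $B$ we have $|x-y|=|x \wedge y|=|\delta|<1$. At $w \in Z \smallsetminus B$ we have $|\delta|=1$. After scaling, $g$ and $g_1$ have non-zero reductions of the same degree, and the reduction of $(1+\delta t)g_1$ has degree larger by one. So $|x \wedge y|=|x|^2 \geq |x-y|^2$. Lemma \ref{l:move} gives
\[ \chi(x)=\chi(1+\delta\theta)+q^j\chi(x). \]
The same argument for $g=1$, with the same $\delta$, gives $\chi(1+\delta\theta)=0$. Therefore $\chi(x)=0$.

\emph{The case $n \geq 3$.} It is enough to find $y \in K \cap (F+F\theta)$ with $e_{n-1}(xy)=0$, for then the first step applies to $y$ and to $xy$. If $B=\emptyset$ such a $y$ exists by linear algebra. Otherwise scale $x$ so that $e_0(x)=1$, and choose $\delta=\pi^{1/\ell^s}$ with $|x-1|<|\delta|$ on $B$. By the first step we may replace $x$ by $(1+\delta\theta^{n-2})x$. Now $|e_{n-1}(x)|<|\delta|=|e_{n-1}(\theta x)|$ on $B$, and we take
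\[ y=1-\frac{e_{n-1}(x)}{e_{n-1}(\theta x)}\,\theta. \]

\emph{The case $n=2$.} Let $\sigma$ be the non-trivial automorphism of $L/F$. On $Z$ the polynomial $\bar f$ is separable, so $|y \wedge 1|=|y-\sigma y|$ for $y \in L^\times$. Let
\[ z=x/\sigma x, \qquad u=z-\sigma z, \qquad v=z+\sigma z. \]
We have $\chi(z)=2\chi(x)$, $\Nm(z)=1$, $u^2=v^2-4$, and $|u|<1$ on $B$. We can assume that $z^2 \notin F$, that is $uv \neq 0$.

Suppose that $\ell$ is odd. Choose $\alpha,\beta \in \F_\ell$ with $\alpha^2+4\beta^2=-1$ and $\beta \neq 0$, and let $y=1+(1-\alpha)u^2/4+\beta u$. Then $|y|=1$ on $Z$, because $|y-\sigma y|=1$ if $|u|=1$, and $|y-1|<1$ if $|u|<1$. So $c=\Nm(y)$ is a unit in $R$. It is a polynomial over $\F_\ell$ in $u^2$, which takes the value $1$ at $0$ and the value $-1$ at $-4$. Hence $|c-1| \leq |u|^2$ and $|c+1| \leq |v|^2$. We also have $z^2-1=zu$, $z^2+1=zv$ and $\max(|u|,|v|)=1$. Therefore
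\[ |z^2-c| \leq |uv|=|z^2 \wedge c| \leq 1 \quad \text{on } Z. \]
As $|uv|<1$ on $B$, Lemma \ref{l:move} gives $\chi(z^2)=\chi(c)=0$.

Suppose that $\ell=2$, so that $u=v \in R$. Let $c$ be the square root of $\Nm(1+u\theta/(\theta+\sigma\theta))$. It is a unit in $R$, and $c^2=1+u+u^2b$ with $b \in R$. We find $\Nm(z-c)=u(1+c+ub)$ and $|1+c|^2 \leq |u|$. So $|z-c|^2 \leq |u|^{3/2}$ on $Z$, while $|z \wedge c|=|u|$. Lemma \ref{l:move} gives $\chi(z)=0$.
\end{proof}

\section{Construction of a symbol of lower degree}
\label{s:lower}

We keep the notation of section \ref{s:frob}, and our goal is to show that $\chi_f=0$. By Proposition \ref{p:cong} we can assume that $B \neq \emptyset$. Note that $|\pi|=|\Delta|^n$ on $B$.

\subsection{Localization}

For any monic $h \in F[t]$ of degree $n$, let $B_h$ be the set of valuations $w$ such that $h \in \OO_w[t]$, $\bar h$ is irreducible and $|\Delta_h|<1$. Thus $B_f=B$. If $w \in B_h$ and $|h-h'|_w<1$ for another such polynomial $h'$, then $w \in B_{h'}$.

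\begin{defi}
Let $\HH$ be the set of monic $h \in F[t]$ of degree $n$ such that $|h-f|<1$ on $B$, and such that for some $N$ we have $|\Delta_h| \geq |\pi|^N$ on $B$. For $h \in \HH$ let $C_h=B_h \smallsetminus B$.
\end{defi}

Any $h \in \HH$ is irreducible and satisfies $\varphi h \neq h$, so Proposition \ref{p:cong} applies to $\chi_h$. We have $B \subset B_h$, and $|h-f| \geq 1$ on $C_h$. Of course $f \in \HH$ and $C_f=\emptyset$.

\begin{lemm} \label{l:cut}
Let $h_1,\dots,h_r \in \HH$, and let $g \in F[t]$ be such that $|g|=1$ on $B$. There is $\eta \in F$ such that $|\eta|<|\pi|$ on $B$ and $|\eta|>\max(1,|g|)$ on each $C_{h_i}$.
\end{lemm}
\begin{proof}
Let $m$ be the minimal polynomial over $\F_\ell$ of a generator of the field with $q^{n!}$ elements. If $w \in B_h$, then $\bar h$ has coefficients in $\F_q$ and is irreducible over $k_w$, so $m$ has no root in $k_w$. The homogenization of $m$ therefore satisfies $|m(a,b)|=\max(|a|,|b|)^{\deg m}$ on $Y=\bigcup_h B_h$. By induction, for any finite family $(a_i)$ in $F$ there are $b \in F$ and $D \geq 1$ such that $|b|=\max_i|a_i|^D$ on $Y$. Call $b$ a gauge of the family.

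We can assume that $r \geq 1$ and that $h_i \neq f$ for all $i$. Let $b_i$ and $b_i'$ be gauges of the coefficients of $h_i-f$ and of $\Delta_{h_i}$. By the first point of Proposition \ref{p:M}, for $N$ large $b_i^N/b_i'$ has value $<|\pi|$ on $B$. It has value $>1$ on $C_{h_i}$. We take for $\eta$ the product of a gauge of $(b_i^N/b_i')_i$ and a gauge of the family formed by $1$ and the coefficients of $g$.
\end{proof}

For $g \in P$ and any valuation $w$, let $[g]_w$ be the line in $k_w[t]$ spanned by the reduction of $g/c$, where $c \in F^\times$ and $|c|=|g|$. For $w \in B_h$ this is the class attached in section \ref{s:frob} to the image of $g$ in $F[t]/h$. Let $[g]=([g]_w)_{w \in B}$, and
\[ T=\{[g] \mid g \in P\} \subset \prod_{w \in B}(k_w[t]/\bar f)^\times/k_w^\times. \]
For every $h \in \HH$, the map $g \mapsto [g]$ defines a surjective homomorphism $(F[t]/h)^\times \to T$. Since $\bar f$ has coefficients in $\F_q$ on $B$, the map $[g] \mapsto [\varphi g]$ is an automorphism of $T$, which we still denote by $\varphi$. Let $T_0$ be the subgroup of classes $[g]$ with $|g|=1$ on $B$. It contains all $n$-th powers, as one sees by considering $x^n/\Nm(x)$ for $x \in L^\times$.

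\begin{prop} \label{p:loc}
For $h \in \HH$ there is a unique homomorphism $\chi_h^B : T \to \Q$ such that
\[ \chi_h(g_1)-\chi_h(g_2)=\chi_h^B([g_1])-\chi_h^B([g_2]) \]
whenever $g_1,g_2 \in P$ satisfy $[g_1]_w=[g_2]_w$ for all $w \in C_h$. We have $\chi_h^B \circ \varphi=q\chi_h^B$.
\end{prop}
\begin{proof}
Consider the subgroup of $(F[t]/h)^\times$ of elements having trivial class on $C_h$, and let $T_h$ be its image in $T$. By Proposition \ref{p:cong}, the restriction of $\chi_h$ to this subgroup factors through $T_h$. If $g \in P$, $|g|=1$ on $B$ and $\eta$ is given by Lemma \ref{l:cut}, then $g+\eta$ has trivial class on $C_h$ and $[g+\eta]=[g]$. So $T_0 \subset T_h$, the group $T/T_h$ is torsion, and the homomorphism $T_h \to \Q$ extends uniquely to $T$. If $g$ has trivial class on $C_h$ then so does $\varphi g$. The last equality thus holds on $T_h$, and so on $T$.
\end{proof}

\subsection{A reciprocity law}

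For $h \in \HH$ let $\varepsilon(h)=[\Delta_h] \in T$. We say that $h,h' \in \HH$ are \emph{transverse} if $h \neq h'$ and $|h-h'| \geq 1$ on $C_h$. This relation is symmetric, since any $w \in C_{h'}$ with $|h-h'|_w<1$ belongs to $C_h$.

\begin{lemm} \label{l:rec}
If $h,h' \in \HH$ are transverse, then
\[ \chi_h^B(\varepsilon(h')) = \chi_h^B([h-h'])-\chi_{h'}^B([h-h']) = -\chi_{h'}^B(\varepsilon(h)). \]
\end{lemm}
\begin{proof}
Let $d=h-h'$, and for $j \geq 1$ let
\[ d_j=\varphi^jh-h'=\varphi^jd-\sum_{i=0}^{j-1}\varphi^i\Delta_{h'}. \]
By Proposition \ref{p:M}, for $j$ large we have $|\varphi^jd|<|\Delta_{h'}|$ on $B$. Then $d_j \in P$ and $[d_j]=\varepsilon(h')$. Expanding both sides of $S(\varphi^jh,h')=q^jS(h,h')$ using \eqref{e:line}, we obtain
\[ q^j\bigl(\chi_h(d_j)-\chi_h(d)\bigr)=\chi_{h'}(d_j)-\chi_{h'}(\varphi^jd). \]
On $C_h$ we have $|d_j-d|<1 \leq |d|$, and on $C_{h'}$ we have $|d_j-\varphi^jd|<1 \leq |\varphi^jd|$. So Proposition \ref{p:loc} applies to both sides, and
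\[ q^j\bigl(\chi_h^B(\varepsilon(h'))-\chi_h^B([d])+\chi_{h'}^B([d])\bigr)=\chi_{h'}^B(\varepsilon(h')). \]
This holds for all large $j$, so the term in parentheses vanishes. This is the first equality. The second one follows by exchanging $h$ and $h'$.
\end{proof}

\begin{lemm} \label{l:exist}
For any $y \in T_0$ and $h_1,\dots,h_r \in \HH$, there is $h' \in \HH$ transverse to each $h_i$ and such that $\varepsilon(h')=y$.
\end{lemm}
\begin{proof}
Write $y=[g]$ with $|g|=1$ on $B$. Let $\delta=\pi^{1/\ell^s}$ with $\ell^s>n$, so that $|\Delta|<|\delta|<1$ on $B$. Apply Lemma \ref{l:cut} to the polynomial $f+\delta g$, and let $h'=f+\delta g+\eta$. Then $|\Delta_{h'}-\delta g|<|\delta|$ on $B$, so $h' \in \HH$ and $\varepsilon(h')=y$. On $C_{h_i}$ we have $|h'|>1=|h_i|$. Since $|\Delta_{h'}|=|\delta|$ on $B$, all but finitely many values of $s$ give a polynomial distinct from the $h_i$.
\end{proof}

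\begin{prop} \label{p:Sprime}
There is an antisymmetric bimultiplicative map $S' : T \times T \to \Q$ such that $\chi_h^B=S'(\varepsilon(h),\cdot)$ for all $h \in \HH$. It satisfies $S'(x,\varphi y)=qS'(x,y)$.
\end{prop}
\begin{proof}
By Lemmas \ref{l:rec} and \ref{l:exist}, given $y \in T_0$ and finitely many $h_i \in \HH$, there is a single $h' \in \HH$ with $\varepsilon(h')=y$ such that
\begin{equation} \label{e:swap}
\chi_{h_i}^B(y)=-\chi_{h'}^B(\varepsilon(h_i)) \quad \text{for all } i.
\end{equation}
For $x,y \in T_0$ let $S'(x,y)=\chi_h^B(y)$, where $h \in \HH$ is such that $\varepsilon(h)=x$. By \eqref{e:swap} this does not depend on $h$, is multiplicative in $x$, and is antisymmetric. As $T/T_0$ is torsion, $S'$ extends uniquely to $T \times T$. For any $h \in \HH$ and $y \in T_0$, \eqref{e:swap} now reads $\chi_h^B(y)=-S'(y,\varepsilon(h))$, and this equality extends to $y \in T$. The last assertion follows from Proposition \ref{p:loc}.
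\end{proof}

\subsection{The Steinberg relation}
\label{s:end}

We also denote by $S'$ the pull-back of $S'$ to $L^\times \times L^\times$.

\begin{prop} \label{p:steinberg}
For all $z \in L \smallsetminus \{0,1\}$ we have $S'(z,1-z)=0$.
\end{prop}
\begin{proof}
We proceed in three steps.

1. \emph{Suppose that $|\pi|^N \leq |z| \leq |\pi|^{-N}$ on $B$, for some $N$.} Since $S'(z^\ell,1-z^\ell)=\ell^2S'(z,1-z)$, we can replace $z$ by $z^{1/\ell^s}$ and assume that $|\Delta|^{1/4} \leq |z| \leq |\Delta|^{-1/4}$ on $B$. Let $g \in P$ be such that $g(\theta)=(z-1)\Delta(\theta)$, and let $h=f+g$. Then $\Delta_h=(\Delta+g)-\varphi g$, and on $B$ we have $|g| \leq |\Delta|^{3/4}$ and
\[ |\Delta+g|=|z|\,|\Delta| \geq |\Delta|^{5/4}>|\Delta|^{3/2} \geq |\varphi g|. \]
Thus $h \in \HH$. Writing $\varepsilon=\varepsilon(f)$, we have $\varepsilon(h)=[z]\varepsilon$ and $[f-h]=[1-z]\varepsilon$. The polynomials $f$ and $h$ are transverse because $C_f=\emptyset$. Lemma \ref{l:rec} gives
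\[ S'(\varepsilon,[z]\varepsilon)=S'(\varepsilon,[1-z]\varepsilon)-S'([z]\varepsilon,[1-z]\varepsilon), \]
which simplifies to $S'(z,1-z)=0$.

2. \emph{Suppose that $z=y^{n^2}$ with $y \in L^\times$.} Let $a=\Nm(y)$, so that $|z|=|a|^n$ on $B$. For $c \in F$ let $\nu(c)=\Nm(1+c\theta)$. On $B$ we have $|\nu(c)|=\max(1,|c|)^n$, and $|\nu(c)-1| \leq |c|$ if $|c| \leq 1$. Define
\[ b=\pi\,\frac{\Nm(1-z)}{\nu(a)^n}, \qquad z_1=z\,\frac{\nu(b/a)}{\nu(ba)}. \]
Clearly $[z_1]=[z]$. At $w \in B$ there are three cases.
\begin{itemize}
\item If $|a|<1$, then $|b|=|\pi|$ and $|z_1|=\max(|a|,|\pi|)^n<1$.
\item If $|a|>1$, then $|b|=|\pi|$ and $|z_1|=\min(|a|,|\pi|^{-1})^n>1$.
\item If $|a|=1$, then $|z_1-z| \leq |b|=|\pi|\,|1-z|^n<|1-z|$, and $|z_1|=1$.
\end{itemize}
In each case $z_1 \neq 1$, $[1-z_1]_w=[1-z]_w$ and $|\pi|^n \leq |z_1| \leq |\pi|^{-n}$. By the first step, $S'(z,1-z)=S'(z_1,1-z_1)=0$.

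3. \emph{The general case.} Choose a power $r>1$ of $\ell$ with $(r-1)/n^2 \in \Z[1/\ell]$. As $L$ is perfect, the second step applies to $y^{r-1}$ for any $y \in L$ with $y^r \neq y$. It gives $S'(y,y^r-y)=0$. Let $u=z^r-z$. If $u=0$, then $z$ is a root of unity and there is nothing to prove. Otherwise we take $y=z$, $1-z$ and $z/(z-1)$. For these, $y^r-y$ equals $u$, $-u$ and $-u/(z-1)^{r+1}$. The first two choices give $S'(z,u)=S'(1-z,u)=0$, and the third one then gives $(r+1)S'(z,1-z)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:symbols}]
Pull back $S'$ along the surjection $U_{n-1} \to L^\times$ given by evaluation at $\theta$. The group $F^\times$ has trivial image in $T$, and the map $U_{n-1} \to T$ commutes with $\varphi$. By Propositions \ref{p:Sprime} and \ref{p:steinberg} we obtain a Frobenius symbol of degree $n-1$. So $S'=0$ by the induction hypothesis. Since $C_f=\emptyset$, for all $g \in P$ we have
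\[ \chi_f(g)=\chi_f^B([g])=S'(\varepsilon(f),[g])=0. \]
As explained in section \ref{s:setup}, this implies $S=0$.
\end{proof}

\section{Brauer groups in the cyclotomic tower}

In this section $F$ is any field of characteristic $\ell$, not necessarily perfect. We refer to \cite{GS} for standard facts about Brauer groups and Milnor $K$-theory.

\subsection{Generation by cyclic algebras}
\label{s:cyclic}

\begin{theo} \label{t:K2}
Let $E=F(\zeta)$, where $\zeta$ is a root of unity. Then $K_2(E)/\{F^\times,E^\times\}$ is a torsion group.
\end{theo}
\begin{proof}
The perfect closure of $E$ is the direct limit of copies of $E$ along the Frobenius map, which acts on $K_2(E)$ by $\ell^2$. So passing to perfect closures does not change $F^\times \otimes \Q$, $E^\times \otimes \Q$ or $K_2(E) \otimes \Q$, and we can assume that $F$ is perfect.

Let $s : K_2(E) \to \Q$ be a homomorphism which kills $\{F^\times,E^\times\}$. Let $n=[E:F]-1$, and choose $q$ such that $\zeta^q=\zeta$. Evaluation at $\zeta$ is a surjection $U_n \to E^\times$, and $(\varphi x)(\zeta)=x(\zeta)^q$. So $(x,y) \mapsto s(\{x(\zeta),y(\zeta)\})$ is a Frobenius symbol, and $s=0$ by Theorem \ref{t:symbols}.
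\end{proof}

Let $p \neq \ell$ be a prime number. Let $F_\infty$ be the compositum of $F$ and the $\Z_p$-extension of $\F_\ell$. The group $\Gamma=\Gal(F_\infty/F)$ is trivial or isomorphic to $\Z_p$. Let $V=H^1(F_\infty,\Q_p/\Z_p)$, a discrete $\Gamma$-module. For $\psi \in V$ and $a \in F_\infty^\times$, let $(\psi,a) \in \Br(F_\infty)\{p\}$ be the class of the corresponding cyclic algebra.

\begin{prop} \label{p:gen}
The group $V$ is divisible, and the map
\[ V \otimes F^\times \longrightarrow \Br(F_\infty)\{p\}, \qquad \psi \otimes a \longmapsto (\psi,a) \]
is surjective.
\end{prop}
\begin{proof}
The field $E=F(\mu_{p^\infty})$ equals $F_\infty(\mu_p)$, also when $p=2$. Its degree over $F_\infty$ is prime to $p$, so corestriction from $E$ to $F_\infty$ is surjective on $p$-primary cohomology groups. The group $H^1(E,\Q_p/\Z_p) \simeq E^\times \otimes \Q_p/\Z_p$ is divisible, hence so is $V$.

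By the theorem of Merkurjev and Suslin \cite{MS}, for every $r$ the norm residue map from $K_2(E)/p^r$ to the $p^r$-torsion of $\Br(E)$ is surjective. Using a compatible system of roots of unity we get a surjection $K_2(E) \otimes \Q_p/\Z_p \to \Br(E)\{p\}$. Theorem \ref{t:K2}, applied to the fields $F(\mu_{p^r})$, shows that $K_2(E)/\{F^\times,E^\times\}$ is torsion. Its tensor product with $\Q_p/\Z_p$ is therefore zero. So $\Br(E)\{p\}$ is generated by the classes $(\psi,a)$ with $\psi \in H^1(E,\Q_p/\Z_p)$ and $a \in F^\times$. We conclude by corestriction and the projection formula.
\end{proof}

The relative Brauer group $\Br(F_\infty/F)$ is the image of $\mathrm{Hom}(\Gamma,\Q_p/\Z_p) \otimes F^\times$. In particular it is divisible.

\begin{coro} \label{c:MH}
Let $p$ be any prime number. If $F$ has positive characteristic and $F^\times=F^{\times p}$, then $\Br(F)\{p\}=0$. A field of arbitrary characteristic whose multiplicative group is divisible has trivial Brauer group.
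\end{coro}
\begin{proof}
If $p=\ell$, then $F$ is perfect and the result is classical. If $p \neq \ell$, the tensor product of $F^\times$ with any $p$-primary group is zero. So both $\Br(F_\infty/F)$ and $\Br(F_\infty)\{p\}$ vanish. In characteristic zero the last assertion is known: the field contains $\mu_p$ for every $p$ by \cite[Lemma 14]{HW}, and \cite{MS} applies.
\end{proof}

\begin{coro} \label{c:MW}
Let $p \neq \ell$. Every class in $\Br(F)\{p\}$ is split by a finite Galois extension whose group is a metabelian $p$-group. The maximal Galois $p$-extension $F(p)$ of $F$ satisfies $\Br(F(p))\{p\}=0$.
\end{coro}
\begin{proof}
By Proposition \ref{p:gen} the class is split by the maximal abelian $p$-extension of $F_\infty$, which is Galois over $F$. For the second assertion, apply the first one to $F(p)$, which has no non-trivial Galois $p$-extension.
\end{proof}

\subsection{Divisible subgroups}

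Suppose that $p \neq \ell$ and $\Gamma \simeq \Z_p$. Let $\Gamma_j$ be the subgroup of index $p^j$, and $F_j$ its fixed field. We will use norm-compatible families in the tower $(F_j)_{j \geq 0}$, in the spirit of Soul\'e's twisting construction \cite{Sou}.

\begin{lemm} \label{l:norms}
Assume that $\Br(F_\infty/F)=0$.
\begin{enumerate}
\item Restriction is an isomorphism $\Br(F) \simeq \Br(F_\infty)^\Gamma$.
\item For any $a \in F^\times$ there is a family $(a_j)_{j \geq 0}$ with $a_j \in F_j^\times$, $a_0=a$ and $\Nm_{F_{j+1}/F_j}(a_{j+1})=a_j$.
\end{enumerate}
\end{lemm}
\begin{proof}
By periodicity and Hilbert's Theorem 90, $H^3(\Gamma/\Gamma_j,F_j^\times)=0$. The Hochschild--Serre spectral sequence then shows that $\Br(F) \to \Br(F_j)^\Gamma$ is surjective. Passing to the limit gives the first point. It also follows that $\Br(F_\infty/F_j)^\Gamma=0$. A non-zero $p$-primary module under a finite $p$-group has non-zero invariants, so $\Br(F_\infty/F_j)=0$. Therefore $F_j^\times/\Nm_{F_{j+1}/F_j}(F_{j+1}^\times) \simeq \Br(F_{j+1}/F_j)$ is trivial, and the $a_j$ can be chosen one after the other.
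\end{proof}

\begin{theo} \label{t:BR}
Let $F$ be a field of positive characteristic and $p$ a prime number. Then $\Br(F)\{p\}$ is zero or contains a non-zero divisible subgroup.
\end{theo}
\begin{proof}
If $p=\ell$, the group $\Br(F)\{p\}$ is divisible because $\mathrm{cd}_\ell(F) \leq 1$. If $p \neq \ell$ and $\Gamma$ is trivial, it is divisible by Proposition \ref{p:gen}. Since $\Br(F_\infty/F)$ is divisible, we can thus assume that
\[ \Gamma \simeq \Z_p, \qquad \Br(F_\infty/F)=0, \qquad \Br(F)\{p\} \neq 0. \]
Then $\Br(F_\infty)\{p\} \neq 0$. By Proposition \ref{p:gen} there are $\psi \in V$ and $a \in F^\times$ with $(\psi,a) \neq 0$. Choose $(a_j)_{j \geq 0}$ as in Lemma \ref{l:norms}.

Let $\mathcal{C}$ be the group of locally constant maps $\xi : \Gamma \to V$, on which $\Gamma$ acts by translation only: $(s\xi)(\gamma)=\xi(s^{-1}\gamma)$. For $\xi \in \mathcal{C}$ choose $j$ such that $\xi$ factors through $\Gamma/\Gamma_j$ and takes values in $V^{\Gamma_j}$, and let
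\[ \Phi(\xi)=\sum_{\gamma \in \Gamma/\Gamma_j}\gamma \cdot (\xi(\gamma),a_j) \in \Br(F_\infty)\{p\}. \]
The norm relations show that this does not depend on $j$. The homomorphism $\Phi$ is $\Gamma$-equivariant. It is non-zero, since it maps the function $\gamma \mapsto \gamma^{-1}\psi$ to $(\psi,a)$.

Let $\gamma_0$ be a topological generator of $\Gamma$, and let $\partial=\gamma_0-1$ act on $\mathcal{C}$. Its kernel is the group $V$ of constant maps. It is locally nilpotent because $V$ is $p$-primary. It is surjective because the sum of any $\xi \in \mathcal{C}$ over $\Gamma/\Gamma_j$ vanishes for $j$ large. Let $r \geq 1$ be minimal such that $D=\Phi(\ker\partial^r)$ is non-zero. Then $D$ is fixed by $\gamma_0$, hence by $\Gamma$. Moreover $D$ is a quotient of $\ker\partial^r/\ker\partial^{r-1}$, which $\partial^{r-1}$ maps isomorphically onto $V$. So $D$ is divisible, and by Lemma \ref{l:norms} it is a subgroup of $\Br(F)\{p\}$.
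\end{proof}

\subsection{Comments}

Rational coefficients are used in an essential way in the proof of Theorem \ref{t:symbols}. In Proposition \ref{p:cong} and Lemma \ref{l:rec} we divide by integers of the form $q^j-1$, and these are divisible by $p$ when $\zeta$ has order $p$. For this reason we obtain generation by cyclic algebras over $F_\infty$ but not over $F$, and we do not answer Albert's question in positive characteristic.

\end{document}
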